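\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\X}{{\overline{X}}}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\dd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
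\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\pardeg}{pardeg}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em,itemsep=3pt}

\title[Finite-energy connections and parabolic sheaves]{Finite-energy Hermitian--Einstein connections and parabolic sheaves on normal complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\X$ be a compact normal complex space with a Gauduchon metric, and let $D$ be any reduced Weil divisor. We prove that the Hermitian--Einstein connections of finite Yang--Mills energy on $\X_{\reg}\setminus D$ are classified by the polystable parabolic sheaves on $(\X,D)$. Nothing is assumed about the singularities of $\X$ and $D$, or about the asymptotics of the connection. In particular, Uhlenbeck limits with bounded energy are parabolic in every rank and dimension.
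\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Kobayashi--Hitchin correspondence identifies Hermitian--Einstein connections on a compact complex manifold with polystable bundles \cite{Don85,UY,LY}. On the complement of a divisor, one expects the connections of finite Yang--Mills energy to correspond to polystable parabolic sheaves. This is the form of the correspondence that compactification problems call for, because an energy bound passes to an Uhlenbeck limit while an asymptotic condition need not.

For curves the correspondence goes back to Mehta--Seshadri \cite{MS}. For a smooth curve in a surface it rests on the work of Sibner--Sibner \cite{SS}, Kronheimer--Mrowka \cite{KM}, Biquard \cite{Biq96} and Li--Narasimhan \cite{LN}. In that setting X.~Li and Tian \cite{LT26} recently compactified the rank-two moduli space over a Gauduchon surface, and they name normal crossings and higher dimensions as the next cases.

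In higher dimensions, Hermitian--Einstein metrics have been constructed for simple normal crossing divisors in K\"ahler manifolds \cite{Li,Moc,JL} and for smooth divisors in Gauduchon manifolds \cite{LT25}. In these theorems the parabolic structure is given in advance, and the metric is required to be compatible with it. When there is no divisor, Bando--Siu \cite{BS} classified all finite-energy solutions on a K\"ahler manifold by reflexive sheaves. On normal K\"ahler spaces, existence is proved in \cite{Chen,CGN}, and Chen \cite{Chen} obtains the classification for spaces that are smooth in codimension two.

Let $\X$ be a connected normal complex space of dimension $n\ge2$, let $D$ be a reduced Weil divisor, possibly empty, and put $X:=\X_{\reg}\setminus D$. We consider two moduli sets. The first, $\mathcal M^{\mathrm{HE}}_{L^2}(X,\omega)$, consists of the isometry classes of reflexive sheaves on $X$ carrying a Hermitian--Einstein metric with square-integrable curvature (Definition~\ref{def:pair}). The second, $\mathcal M^{\mathrm{par}}_{\mathrm{pst}}(\X,D)$, consists of the isomorphism classes of polystable parabolic sheaves with real weights (Definition~\ref{def:par}). Our main result identifies them.

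\begin{theorem}[Theorem~\ref{thm:existence}, Proposition~\ref{prop:polystable}]\label{thm:main}
Suppose that $\X$ is compact and that $\omega$ is a Gauduchon metric on $\X$, for example a K\"ahler metric. Passing to holomorphic sections of prescribed growth defines a bijection
\[
\mathcal M^{\mathrm{HE}}_{L^2}(X,\omega)\xrightarrow{\ \sim\ }\mathcal M^{\mathrm{par}}_{\mathrm{pst}}(\X,D).
\]
Near a generic point of $D$, where $D=\{z=0\}$, every finite-energy Hermitian--Einstein metric is uniformly equivalent to $\diag(|z|^{2\alpha_1},\dots,|z|^{2\alpha_r})$ in an adapted holomorphic frame.
\end{theorem}

Thus compatibility with a parabolic structure is a consequence of finite energy. For $D=\varnothing$ the theorem removes the hypothesis of smoothness in codimension two from \cite{Chen}; this case includes all normal K\"ahler surfaces. The existence half includes normal crossing divisors in non-K\"ahler manifolds of any dimension, a case left open in \cite{LT25}. If $\X$ is projective, it follows that every finite-energy Hermitian--Einstein bundle on $X$ is algebraic.

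The passage from metrics to sheaves is local and does not use the equation.

\begin{theorem}[Sections~\ref{sec:surface} and \ref{sec:higher}]\label{thm:local}
Let $(E,h)$ be a finite-energy pair on $X$, with $\X$ normal but not necessarily compact. The sheaves $\E_t$ of sections of order at least $t$ along $D$ are coherent on $\X$ and form a parabolic sheaf. Near a generic point of $D$ and in an adapted frame, $h$ is equivalent to $\diag(|z|^{2\alpha_a})$ on almost every disc of a divisor chart.
\end{theorem}

The earlier extension theorems closest to this one all concern manifolds. They are those of Bando and Bando--Siu in codimension two \cite{Ban,BS}, those of Biquard for curves and for a smooth curve in a surface \cite{Biq92,Biq96}, and the Thullen-type theorems of Shevchishin \cite{She} and Siu \cite{Siu}, in which the bundle is already defined across part of the divisor.

Combined with interior Uhlenbeck compactness, Theorem~\ref{thm:main} gives the following.

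\begin{corollary}[Section~\ref{sec:compact}]\label{cor:compact}
In the setting of Theorem~\ref{thm:main}, let $(E_j,H_j)$ be Hermitian--Einstein vector bundles of rank $r$ on $X$ with $\int_X|F_{H_j}|^2\le c$. A subsequence converges modulo gauge, outside a closed subset of $X$ of locally finite $(2n-4)$-dimensional measure, to the connection of a polystable parabolic sheaf on $(\X,D)$. The weights converge in $\RR/\ZZ$. In particular, if $n=2$, the polystable parabolic sheaves with given rank and weights and with energy at most $c$ form a sequentially compact family.
\end{corollary}

We do not describe the energy that may be lost on $D\cup\Sing\X$ in such a limit.

The main difficulty lies in codimension two, where neither $\X$ nor $D$ has a normal form. We handle it with an extension criterion, Proposition~\ref{prop:criterion}, which involves only the form $\tr(F\wedge F)$. No metric on the base enters, so the criterion can be applied after a branched projection to $\CC^2$. As in Atiyah's description of instantons \cite{Ati}, we regard the bundle as a family of bundles on $\PP^1$. Donaldson's functional on these lines is non-negative, and it is superharmonic up to a potential of $\tr(F\wedge F)$; this is a form of Quillen's curvature formula \cite{Qui}.

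To use the criterion, the metric must be smoothed across the divisor. Smoothing creates errors that are linear in the local $L^2$ norms of the curvature, whereas only the squares of these norms are summable. The linear errors cancel pointwise when one averages over the filtration. This averaging is modelled on the formula of Iyer--Simpson \cite{IS} for the parabolic Chern character.

For existence we combine the perturbed equation of Uhlenbeck--Yau with degenerating metrics on a resolution, as in \cite{BS}, and with orbifold approximations of the weights. The approximating metrics are allowed to violate the Gauduchon condition, which avoids the obstacle pointed out in \cite{LT25}.

The paper is arranged as follows.

Section~\ref{sec:pre} fixes the definitions and studies growth along transversal discs.

Section~\ref{sec:criterion} proves the extension criterion.

Sections~\ref{sec:surface} and \ref{sec:higher} prove Theorem~\ref{thm:local}, first on surfaces and then in general.

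Section~\ref{sec:existence} constructs finite-energy Hermitian--Einstein metrics on stable parabolic sheaves.

Section~\ref{sec:poly} proves polystability and uniqueness, and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:compact}.

\section{Preliminaries}\label{sec:pre}

We use the following conventions.
\begin{itemize}[leftmargin=2em]
\item A Hermitian metric $\omega$ on $\X$ is locally the restriction of a Hermitian metric under an embedding into $\CC^N$. It is \textbf{Gauduchon} if $\dd\db\omega^{n-1}=0$ on $\X_{\reg}$.
\item We write $\Theta_h:=\ii F_h$ and $\Delta:=\Lambda_\omega\ddb$. The Hermitian--Einstein equation is $\Lambda\Theta_h=\lambda$, with $\lambda$ constant.
\item A point is \textbf{generic} if it lies outside a suitable analytic subset of codimension at least two in $\X$.
\item A \textbf{divisor chart} is a polydisc in $\X_{\reg}$ with coordinates $(z,w)\in\CC\times\CC^{n-1}$ in which $D=\{z=0\}$. Its \textbf{discs} are the sets $\{w=\mathrm{const}\}$.
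\item For $\alpha\in\RR^r$ we put $K_\alpha:=\diag(|z|^{2\alpha_a})$. The frame dual to $(s_a)$ is written $(s_a^*)$.
\end{itemize}

\subsection{Finite-energy pairs and parabolic sheaves}

\begin{definition}\label{def:pair}
A \textbf{finite-energy pair} $(E,h)$ consists of a reflexive coherent sheaf $E$ on $X$ and a smooth Hermitian metric $h$, defined outside an analytic set $A\subset X$ of codimension at least three that contains the singular set of $E$. We require $\int_{K\cap X}|F_h|^2\omega^n<\infty$ for every compact $K\subset\X$. Enlarging $A$ does not change the pair.
\end{definition}

For $n=2$ this is a Hermitian vector bundle on $X$. No extension to $\X$ is assumed.

\begin{definition}\label{def:par}
A \textbf{parabolic sheaf} $\E_*$ on $(\X,D)$ is a decreasing, left-continuous family $(\E_t)_{t\in\RR}$ of reflexive coherent sheaves on $\X$, all equal on $X$, with $\E_{t+1}=\E_t(-D)$.
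\end{definition}

This is the reflexive case of the notion in \cite{MY}. Near a generic point of a component $D_i$ there are \textbf{weights} $\alpha_a=\alpha_{i,a}\in[0,1)$ and an \textbf{adapted frame} $(e_a)$ such that
\[
\E_t=\bigoplus_a z^{\lceil t-\alpha_a\rceil}\OO\, e_a .
\]
Suppose $\X$ is compact and $\omega$ is Gauduchon. We set
\[
\pardeg\E_*:=\deg\E_0+\sum_{i,a}\alpha_{i,a}\int_{D_i}\omega^{n-1}.
\]
Here $\deg\E_0$ is the integral of $c_1(\det\pi^*\E_0)\wedge\pi^*\omega^{n-1}$ over a resolution $\pi$; exceptional divisors contribute nothing to it. A saturated subsheaf $\mathcal S\subset\E_0$ inherits a parabolic structure $\mathcal S_*$. Stability and polystability are defined by the slope $\pardeg/\rk$. We put
\begin{equation}\label{eq:lambda}
\lambda(\E_*):=\frac{2\pi n\pardeg\E_*}{\rk\E_0\cdot\int\omega^n}.
\end{equation}

\subsection{Comparison of Hermitian metrics}

Let $H=he^\sigma$. The function $|\sigma|=(\tr\sigma^2)^{1/2}$ is the pointwise Riemannian distance from $h$ to $H$. Put $H_y:=he^{y\sigma}$ and
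\[
P_y:=\ii\tr(\dd_{H_y}\sigma\wedge\db\sigma),\qquad P:=\int_0^1P_y\,dy,\qquad Q:=\int_0^1(1-y)P_y\,dy .
\]
The next identities are the usual Bott--Chern formulas \cite{Don85,Sim}.

\begin{lemma}
We have $P\ge Q\ge\frac12\ii\dd|\sigma|\wedge\db|\sigma|$, and
\begin{align}
\tr\bigl(\sigma(\Theta_H-\Theta_h)\bigr)&=P-\tfrac12\ddb|\sigma|^2,\label{eq:BC1}\\
\tr\Theta_H^2-\tr\Theta_h^2&=-2\ddb\bigl(\tr(\sigma\Theta_h)+Q\bigr),\label{eq:BC2}\\
\Delta|\sigma|&\ge-|\sigma|^{-1}\tr\bigl(\sigma(\Lambda\Theta_H-\Lambda\Theta_h)\bigr)\quad\text{where }\sigma\ne0.\label{eq:dist}
\end{align}
\end{lemma}

\begin{proof}
Since $\db|\sigma|^2=2\tr(\sigma\db\sigma)$, the Cauchy--Schwarz inequality for $H_y$ gives $P_y\ge\ii\dd|\sigma|\wedge\db|\sigma|$. From $\frac d{dy}\Theta_{H_y}=\ii\db\dd_{H_y}\sigma$ and the Bianchi identity we get
\[
\tfrac d{dy}\tr(\sigma\Theta_{H_y})=P_y-\tfrac12\ddb|\sigma|^2,\qquad
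\tfrac d{dy}\tr\Theta_{H_y}^2=-2\ddb\tr(\sigma\Theta_{H_y}).
\]
Integration in $y$ gives \eqref{eq:BC1} and \eqref{eq:BC2}. Inequality \eqref{eq:dist} follows from \eqref{eq:BC1} and the lower bound for $P_y$.
\end{proof}

We quote four known results.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item On a compact K\"ahler manifold with non-empty boundary, the Dirichlet problem for $\Lambda\Theta_H=0$ has a smooth solution \cite{Don92}.
\item Consider the equation
\begin{equation}\label{eq:pert}
\Lambda\Theta_H-\lambda+\tau\sigma=0,\qquad H=he^\sigma,\quad 0\le\tau\le1 .
\end{equation}
Smooth bounds on $\omega$ and $h$ and a local bound on $|\sigma|$ imply interior bounds on all derivatives of $\sigma$ \cite{BS,ZZZ21}.
\item For $\tau>0$, equation \eqref{eq:pert} has a smooth solution on every compact Hermitian orbifold. Indeed, along the associated heat flow, $e^{\tau t}$ times the norm of the left side is a subsolution of the heat equation, so the flow converges exponentially. This uses neither stability nor the Gauduchon condition. See \cite{UY,ZZZ21}, and \cite{ZZZ25} for the orbifold setting.
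\item A measurable function on a polydisc that agrees almost everywhere with a meromorphic function on almost every line in each coordinate direction agrees almost everywhere with a meromorphic function \cite{Shi}.
\end{enumerate}

\subsection{Growth along the divisor}

Parts (i) and (iii) of the next lemma are due to Biquard \cite{Biq92}.

\begin{lemma}\label{lem:disc}
Let $(E,h)$ be a Hermitian holomorphic bundle on $\{0<|z|\le1\}$ with $\kappa:=\|F_h\|_{L^2}<\infty$.
\begin{enumerate}
\item In some holomorphic frame, $h$ is uniformly equivalent to $K_\alpha$ with $\alpha\in[0,1)^r$.
\item Let $s$ be a holomorphic section and $u:=\log^+(|s|\,|z|^{-t})$. Then $u$ is bounded if and only if $u\,|z|^{-2}(\log|z|)^{-2}$ is integrable near $0$. In that case $\sup u\le\sup_{|z|=1}u+C\kappa$.
\item The holonomy around $\{|z|=\rho\}$ lies within $C\kappa\rho$ of the conjugacy class of $e^{-2\pi\ii\alpha}$.
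\end{enumerate}
\end{lemma}

\begin{proof}
By (F1) there is a flat metric $he^\sigma$ on $\{\varepsilon\le|z|\le1\}$ with $\sigma=0$ on the boundary. By \eqref{eq:dist} and \eqref{eq:BC1}, we have $|\sigma|\le C\kappa$ and $\int P\le C\kappa^2$. As $\varepsilon\to0$ we obtain a flat metric equivalent to $h$, whose connection differs from that of $h$ by an $L^2$ form. Diagonalizing its holonomy proves (i). The integral of an $L^2$ form over suitable small circles tends to zero, so the holonomy of $h$ has the same limit. Across an annulus the holonomy class moves by at most $C\int|F_h|$, which gives (iii).

For (ii), let $g_a$ be the components of $s$ in the frame of (i). The function $\log^+(|g_a|\,|z|^{\alpha_a-t})$ is subharmonic, so its circle means are convex in $\log|z|$. Either they are bounded, and then so is the function, or they are at least $c\log(1/|z|)$ near $0$. The last assertion follows from $\Delta u\ge-C|F_h|$ and the maximum principle.
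\end{proof}

\begin{definition}\label{def:order}
A holomorphic section $s$ of $E$ has \textbf{order at least $t$} if almost every point of $D$ in its domain has a divisor chart on which
\[
\int\log^+\bigl(|s|_h|z|^{-t}\bigr)\frac{dV}{|z|^2(\log|z|)^2}<\infty .
\]
For an open set $U\subset\X$, let $\E_t(U)$ be the space of such sections on $U\cap X$.
\end{definition}

Convergence of the integral near a point does not depend on the chart.

\begin{lemma}[Slicing]\label{lem:slice}
Let $C_w$ be the fibres of a holomorphic map from an open subset of $\X$ to $\CC^{n-1}$. Assume that they are curves meeting $D$ in discrete sets. Then $s$ has order at least $t$ if and only if, for almost every $w$, we have $|s|=O(|z|^t)$ on $C_w$ at each point of $C_w\cap D$. Consequently $\E_t$ is left-continuous in $t$.
\end{lemma}

\begin{proof}
By Sard's theorem and the coarea formula, almost every $C_w$ is smooth, is transversal to $D$, misses $A$, and carries locally $L^2$ curvature. If $s$ has order at least $t$, Fubini's theorem and Lemma~\ref{lem:disc}(ii) give the bound on almost every $C_w$.

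Conversely, almost every point of $D$ has a divisor chart whose discs lie in the $C_w$ and have their boundary circles in a compact subset of $X\setminus A$. Lemma~\ref{lem:disc}(ii) then gives
\begin{equation}\label{eq:supz}
\sup_z\log^+\bigl(|s|\,|z|^{-t}\bigr)\le C+C\kappa(w),
\end{equation}
where $\kappa(w)$ is the $L^2$ norm of $F_h$ on the disc. Since $\kappa\in L^2$, the integral converges. Left-continuity holds on each disc by Lemma~\ref{lem:disc}(i).
\end{proof}

The same proof applies when $A$ has codimension two. We shall also use the following fact, seen from Laurent coefficients: a holomorphic function defined off a hypersurface extends across it if its restriction to almost every transversal disc does.

\section{An extension criterion in terms of the second Chern form}\label{sec:criterion}

\begin{proposition}\label{prop:criterion}
Let $(V_j,h_j)$, $1\le j\le l$, be Hermitian holomorphic bundles on a punctured neighbourhood of $0\in\CC^2$, and let $\mu_j>0$. Suppose that
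\[
\sum_j\mu_j\tr(\Theta_{h_j}\wedge\Theta_{h_j})\ge-g\,dV
\]
for an integrable function $g\ge0$. Then every $V_j$ extends across $0$ as a coherent sheaf.
\end{proposition}

\begin{proof}
We may assume that the neighbourhood contains the closed unit bidisc.

\emph{Step 1: closing up the discs.} By Grauert's theorem, $V_j$ is trivial on $\{\frac12<|z|<1\}\times\{|w|<1\}$. Fix $w_0\ne0$. After multiplying the trivialization by a matrix depending only on $z$, we may assume that it extends to a frame on the whole disc $\{w=w_0\}$. We use it to extend $V_j$ trivially to $z=\infty$. We also change $h_j$ on $\{|z|>\frac35\}$ so that it is the standard metric for $|z|\ge\frac34$. After shrinking the $w$-disc, the hypothesis still holds.

The restriction of $V_j$ to $\PP^1\times\{w\}$ is trivial for $w=w_0$. By semicontinuity it is trivial for all $j$ and all $w\neq0$ outside a set $J$ that is discrete in the punctured disc. For such $w$ let $s_j(\cdot,w)$ be the global frame equal to $I$ at $z=\infty$. It is holomorphic in $(z,w)$. Let $k_j$ be the flat metric for which $s_j$ is orthonormal, write $h_j=k_je^{\sigma_j}$, and put
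\[
M_j(w):=\int_{\PP^1\times\{w\}}Q(k_j,h_j)\ge0,\qquad M:=\sum_j\mu_jM_j .
\]
Integrating \eqref{eq:BC2} over the fibres gives $\Delta M\le G$ off $J\cup\{0\}$, with $G\geq0$ integrable. Let $\Phi\ge0$ be the Green potential with $\Delta\Phi=-G$. Then $M+\Phi$ is non-negative and superharmonic off $J\cup\{0\}$. It therefore extends superharmonically across $J$, and then across $0$.

\emph{Step 2: $M$ controls the frames.} We claim that
\begin{equation}\label{eq:coercive}
\log^+\|s_j(z,w)^{\pm1}\|\le C(M_j(w)+1)\qquad\text{for }|z|\ge2 .
\end{equation}
Fix $j$ and $w$, drop the index, and put $\xi=1/z$. On $\{|\xi|\le1\}$ both metrics are flat. Hence $u:=|\sigma|=|\log s^\dagger s|$ is subharmonic there, where $s^\dagger$ is the adjoint matrix. Let $L$ be the mean of $u$ on $\{|\xi|=1\}$. On $\{|\xi|\le\frac12\}$ we have $u\le3L$, and so $\|s^{\pm1}\|\le e^{3L/2}$.

Since $s=I$ at $\xi=0$, the Schwarz lemma shows that $u\le1$ on the circle $|\xi|=ce^{-3L/2}$, for a small constant $c$. Comparing the means over the two circles, we obtain for $L\ge1$
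\[
(L-1)^2\le C(L+1)\int_{|\xi|\le1}|\nabla u|^2\le C(L+1)M_j(w).
\]
Thus $L\le C(M_j(w)+1)$, which proves \eqref{eq:coercive}.

\emph{Step 3: meromorphy.} Let $m(w_1)$ be the mass at $w_1$ of the Riesz measure of $M+\Phi$. The mean of $M$ on $\{|w-w_1|=\rho\}$ is at most $(m(w_1)+o(1))\log(1/\rho)$. For $w_1\in J$, \eqref{eq:coercive} shows that $s_j^{\pm1}$ has a pole of order at most $Cm(w_1)$ along $\{w=w_1,\ |z|>2\}$. The masses are locally summable, so only finitely many points of $J$ near $0$ are actual poles. The same estimate at $w_1=0$ then shows that the singularity along $\{w=0,\ |z|>2\}$ is a pole of finite order.

A section defined off a connected curve extends across the curve as soon as it extends across an open part of it. Hence, for large $k$, the sections $w^ks_j$ and $w^ks_j^*$ are holomorphic on a punctured neighbourhood of $0$, and they are frames where $w\ne0$.

Now exchange $z$ and $w$ and repeat the argument. Together the two constructions give finitely many sections generating $V_j$, and finitely many generating $V_j^*$, on a punctured neighbourhood of $0$. The matrix of their pairings extends across $0$ by Hartogs' theorem. Its image is a coherent extension of $V_j$.
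\end{proof}

\section{From finite energy to parabolic sheaves on surfaces}\label{sec:surface}

\subsection{Regularization of the metric}

Let $M\subset\CC^N$ be a smooth locally closed complex surface with the induced K\"ahler metric. Fix a small absolute constant $\varepsilon_1$. Let $d(x)$ be the supremum of the radii $\rho\le1$ for which the intrinsic ball $B(x,\rho)$ is relatively compact in $M$ and has second fundamental form at most $\varepsilon_1/\rho$. The function $d$ is $1$-Lipschitz. The ball $B(x,d(x))$ is a holomorphic graph of small slope, so $B(x,d(x)/2)$ has uniformly bounded geometry after rescaling.

\begin{lemma}\label{lem:reg}
Suppose that $\|F_h\|_{L^2(M)}$ is sufficiently small, and put $\delta(x):=\|F_h\|_{L^2(B(x,d(x)/2))}$. There is a smooth metric $\tilde h$ such that
\[
|\nabla^kF_{\tilde h}|(x)\le C_k\,\delta(x)\,d(x)^{-2-k},\qquad
\int_{B(x,d(x)/100)}|\log(h^{-1}\tilde h)|\le C\,d(x)^4 .
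\]
In particular, the $L^2$ norm of $F_{\tilde h}$ on a set $U$ is at most $C$ times that of $F_h$ on $\bigcup_{x\in U}B(x,d(x)/2)$.
\end{lemma}

\begin{proof}
Cover $M$ by balls $B_\nu=B(x_\nu,d(x_\nu)/100)$ such that the balls $10B_\nu$ have bounded overlap. Rescale one of them to unit size, and let $\delta$ be the $L^2$ norm of $F_h$ on $10B_\nu$. On a coordinate ball lying between $8B_\nu$ and $10B_\nu$, use (F1) to solve $\Lambda\Theta_{H_\nu}=0$ with $H_\nu=he^\sigma$ and $\sigma=0$ on the boundary.

By \eqref{eq:dist} we have $\|\sigma\|_{L^2}\le C\delta$. Integrating \eqref{eq:BC1} against $\omega$ gives $\int P\wedge\omega\le C\delta^2$. The connection of $H_\nu$ is anti-self-dual, so $-\tr\Theta_{H_\nu}^2$ is a positive multiple of its energy density. Testing \eqref{eq:BC2} against a cutoff function therefore gives $\|F_{H_\nu}\|_{L^2(6B_\nu)}\le C\delta$. Uhlenbeck's $\varepsilon$-regularity theorem \cite{DK} now gives $|\nabla^kF_{H_\nu}|\le C_k\delta$ on $4B_\nu$.

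On an overlap, $|\log(H_\nu^{-1}H_{\nu'})|$ is subharmonic by \eqref{eq:dist}. Its $L^2$ norm is $O(\delta)$ by the triangle inequality, where $\delta$ now refers to both balls. Hence $b:=H_\nu^{-1}H_{\nu'}=I+O(\delta)$ uniformly on $3B_\nu\cap3B_{\nu'}$. By (F2) all derivatives of $b$ are bounded. The equation $\Lambda\db(b^{-1}\dd_{H_\nu}b)=0$ can then be read as a homogeneous linear elliptic system for $b-I$ with bounded coefficients. So $b=I+O(\delta)$ in every $C^k$ on $2B_\nu\cap2B_{\nu'}$.

Take $\tilde h:=\sum\chi_\nu H_\nu$, for a partition of unity subordinate to the balls $2B_\nu$ with scale-invariant bounds. The two estimates follow, and the last assertion follows from the first by Fubini's theorem.
\end{proof}

\subsection{Adapted frames at smooth points of the divisor}

The next lemma is the elementary part of \cite{SS}.

\begin{lemma}\label{lem:hol}
If $F_h\in L^2$ on $\{0<|z|<1,\ |w|<1\}$, the limit holonomy class of the disc over $w$ is the same for almost every $w$.
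\end{lemma}

\begin{proof}
The holonomy classes around $\{|z|=\rho\}$ over $w$ and over $w'$ differ by at most $C$ times the integral of $|F_h|$ on $\{|z|=\rho\}\times[w,w']$. Average over $\rho\in(\varepsilon,2\varepsilon)$. By the Cauchy--Schwarz inequality, the result is at most $C\|F_h\|_{L^2(\{|z|<2\varepsilon\}\times[w,w'])}$. This tends to zero for segments in almost every horizontal or vertical line of the $w$-plane.
\end{proof}

Fix $\alpha\in[0,1)^r$. Choose $\eta\in(0,\frac13)$ such that every non-zero difference $\alpha_a-\alpha_b$ has distance more than $3\eta$ from $\ZZ$.

\begin{proposition}\label{prop:frame}
There are constants $\delta_0,C>0$, depending on $\alpha$ and $\eta$, with the following property. Let $(E,h)$ be defined on $\{0<|z|<5,\ |w|<5\}$, with limit holonomy $e^{-2\pi\ii\alpha}$. Suppose that
\[
\|F_h\|_{L^2}\le\delta\le\delta_0,\qquad|\nabla^kF_h|\le\delta|z|^{-2-k}\quad(k\le10).
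\]
Then $E$ has a holomorphic frame $(s_a)$ on $\{0<|z|<2,\ |w|<2\}$ such that
\begin{enumerate}
\item $|s_a|\le C|z|^{\alpha_a-\eta}$ and $|s_a^*|\le C|z|^{-\alpha_a-\eta}$;
\item on $\{\frac1{10}\le|z|\le1,\ |w|\le1\}$, the Gram matrix of $(|z|^{-\alpha_a}s_a)$ is within $C\delta$ of $I$ in $C^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $z=e^{x+\ii\theta}$.

\emph{Step 1: all holonomies are close to the limit.} Let $\rho\le4$ and $|w|\le4$. Choose $w'$ with $|w'-w|<\rho/5$ such that the disc over $w'$ has the given limit holonomy and $\int_{|z|<\rho}|F_h(z,w')|^2\le C\delta^2\rho^{-2}$. By Lemma~\ref{lem:disc}(iii), the holonomy around $\{|z|=\rho\}\times\{w'\}$ is within $C\delta$ of the limit class. The cylinder joining this circle to the one over $w$ has area $O(\rho^2)$. By the pointwise bound, the same conclusion holds over $w$.

\emph{Step 2: extension to $z=\infty$.} Parallel transport from one circle gives a unitary frame on $\{1\le|z|\le4,\ |w|\le4\}$ in which the connection is $d+\ii\alpha\,d\theta+a$, with $a=O(\delta)$ in $C^8$. For each $z$, solve $\dd_{\bar w}g+a_{\bar w}g=0$ on $\{|w|\le3\}$ by the Cauchy transform, with $g=I+O(\delta)$. After the change of frame $g$, the $\db$-operator differs from that of the model $(\OO^r,K_\alpha)$ by a term $a'\,d\bar z$, where $a'=O(\delta)$ is holomorphic in $w$.

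Multiplying $a'$ by a cutoff function of $|z|$ preserves integrability. Interpolating the metrics as well, we extend $(E,h)$ from $\{|z|\le2\}$ to $\CC^*\times\{|w|<3\}$ so that it equals the model for $|z|\ge3$. Let $(e_a)$ be the standard frame there. The curvature and holonomy bounds persist up to a constant factor.

\emph{Step 3: an estimate on each cylinder.} Fix $a$ and $w$, and put $\mu:=\alpha_a-\eta$. Let $\mathcal D_w:=\nabla_x+\ii\nabla_\theta=2\bar z\nabla_{\bar z}$. Let $L^2_\mu$ be the space with norm $\|e^{-\mu x}\,\cdot\,\|_{L^2(dx\,d\theta)}$. Conjugation by $e^{\mu x}$ turns $\mathcal D_w$ into $\nabla_x+B$, where $B:=\mu+\ii\nabla_\theta$. On each circle $B$ is self-adjoint, and by Step 1 its spectrum has distance at least $\eta/2$ from $0$. Moreover $|[\nabla_x,B]|\le C|z|^2|F_h|\le C\delta$. Therefore
\[
\|(\pm\nabla_x+B)v\|^2\ge\|\nabla_xv\|^2+\|Bv\|^2-C\delta\|v\|^2\ge\tfrac{\eta^2}8\|v\|^2
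\]
for compactly supported $v$. The cylinder is complete, so this extends to the maximal domains. Hence $\mathcal D_w$ has an inverse on $L^2_\mu$, bounded uniformly in $w$.

Extend $|z|^{-\alpha_a}e_a$ from $\{|z|\ge3\}$ by radial parallel transport, and multiply by $|z|^{\alpha_a}$. Call the result $\tilde e_a$. Integrating the curvature shows that $|\mathcal D_w\tilde e_a|\le C\delta(1+|x|)|z|^{\alpha_a}$, and this term vanishes for $|z|\ge3$. So its $L^2_\mu$ norm is $O(\delta)$. Define
\[
s_a:=\tilde e_a-\mathcal D_w^{-1}(\mathcal D_w\tilde e_a).
\]
This section is holomorphic in $z$, and $\|s_a-\tilde e_a\|_{L^2_\mu}\le C\delta$. The mean value inequality on the cylinder gives
\begin{equation}\label{eq:ends}
|s_a|\le C|z|^\mu\quad(|z|\le4),\qquad|s_a-e_a|\le C|z|^\mu\quad(|z|\ge4).
\end{equation}

\emph{Step 4: holomorphic dependence on $w$.} Identify the cylinders over $w$ and $w'$ by parallel transport along $[w,w']$. Then $\mathcal D_{w'}-\mathcal D_w$ is multiplication by an endomorphism $c$ supported in $\{|z|\le3\}$, with $|c|\le C|z|\int_{[w,w']}|F_h|$. Its norm in $L^2(dx\,d\theta)$ is thus at most $C\int_{[w,w']}\kappa$, where $\kappa\in L^2$ is the $L^2$ norm of $F_h$ on the discs. The difference $s_a(w')-s_a(w)$ lies in $L^2_\mu$, and $\mathcal D_w$ maps it to $-c\,s_a(w')$. By Step 3 and \eqref{eq:ends},
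\[
\|s_a(w')-s_a(w)\|_{L^2_\mu}\le C\int_{[w,w']}\kappa .
\]
The section $s_a$ is continuous, by \eqref{eq:ends}, Montel's theorem and the injectivity of $\mathcal D_w$. The last estimate shows that its weak derivative $\nabla_{\bar w}s_a$ lies in $L^2(dw;L^2_\mu)$. By integrability, this derivative is annihilated by $\mathcal D_w$ for almost every $w$. It therefore vanishes, and $s_a$ is holomorphic.

\emph{Step 5: the dual frame.} The same construction on $E^*$ gives holomorphic sections $s_b'$ that satisfy \eqref{eq:ends} with $e_b^*$ and the exponent $-\alpha_b-\eta$. The holomorphic function $\langle s_a,s_b'\rangle-\delta_{ab}$ is $O(|z|^{\alpha_a-\alpha_b-2\eta})$ at $0$ and $O(|z|^{\alpha_a-\alpha_b-\eta})$ at $\infty$. No integer lies between these exponents, so the function vanishes. Thus $(s_a)$ is a frame with dual $(s_b')$, and (i) holds.

Finally, on compact annuli, $s_a-\tilde e_a$ is $O(\delta)$ in $L^2$ and $\db(s_a-\tilde e_a)=-\db\tilde e_a$ is $O(\delta)$ in $C^4$. Elliptic regularity gives (ii).
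\end{proof}

\begin{corollary}\label{cor:adapted}
Let $h$ have $L^2$ curvature on a two-dimensional divisor chart. Let $\tilde h$ satisfy the conclusions of Lemma~\ref{lem:reg} there, with $d$ comparable to $|z|$ near $D$. After rescaling, Proposition~\ref{prop:frame} applies to $\tilde h$ near every point of $D$. For any frame that it provides, $s_a$ has order at least $\alpha_a$ and $s_a^*$ has order at least $-\alpha_a$ with respect to $h$. Consequently
\[
\E_t=\bigoplus_az^{\lceil t-\alpha_a\rceil}\OO\,s_a ,
\]
and $h$ is equivalent to $K_\alpha$ on almost every curve of any transversal family.
\end{corollary}

\begin{proof}
The energy is scale invariant, so it tends to zero on small charts. By Lemma~\ref{lem:hol}, the proposition applies near each point of $D$ with any $\eta'<\eta$, and gives a frame $(s'_b)$. The coefficient of $s'_b$ in $s_a$ is $O(|z|^{\alpha_a-\alpha_b-2\eta})$. By the choice of $\eta$, it vanishes to order at least $\alpha_a-\alpha_b$. Hence $|s_a|_{\tilde h}=O(|z|^{\alpha_a-\eta'})$.

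By the second estimate in Lemma~\ref{lem:reg}, $|\log(h^{-1}\tilde h)|$ is integrable against the measure in Definition~\ref{def:order}. So $s_a$ has order at least $\alpha_a-\eta'$ for $h$. Let $\eta'\to0$ and use left-continuity. The dual frame is treated in the same way, and the remaining assertions follow from Lemma~\ref{lem:slice}.
\end{proof}

\subsection{Singular points of the surface and of the divisor}

\begin{theorem}\label{thm:surface}
Let $Y\subset\CC^N$ be a reduced surface with isolated singularities, and let $D\subset Y$ be a reduced curve. Let $(E,h)$ be a Hermitian holomorphic bundle on $Y_{\reg}\setminus D$ whose curvature is locally $L^2$ on $Y$. Then every $\E_t$ is coherent on $Y$.
\end{theorem}

\begin{proof}
We work near a point $0\in Y$ and shrink its neighbourhood freely.

\emph{Step 1: projection to the plane.} Choose a linear map $p=(z,w)$ to $\CC^2$ with $|y|\le C|p(y)|$ on $Y$. It is finite. Let $\Gamma=\{f=0\}$ be a reduced curve through $0$ that contains $p(D)$ and the branch locus. After a linear change of coordinates, $|z|\le C|w|$ on $\Gamma$. Put $D':=p^{-1}(\Gamma)$.

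Let $\mathcal W_t$ be the sheaf of sections of $E$ on $Y\setminus D'$ that have order at least $mt$ along each branch of $D'$, where $m$ is the ramification index of $p$ along that branch. It suffices to show that every $\mathcal W_t$ is coherent. Indeed, $\E_t$ is defined by prescribing an order along each branch of $D'$, namely $t$ on $D$ and $0$ on the other branches. Inside a large $\mathcal W_{t_0}$, the condition along one branch says that the class of a section in some $\mathcal W_{t_0}/\mathcal W_{t_1}$ is supported on the other branches and the origin. This defines a coherent subsheaf, and $\E_t$ is a finite intersection of such subsheaves.

By Corollary~\ref{cor:adapted}, $\V_t:=p_*\mathcal W_t$ is locally free off the origin. It equals the direct image of its restriction to the punctured neighbourhood. So it suffices to show that this restriction extends coherently. Let $\tilde h$ be given by Lemma~\ref{lem:reg} on $M:=Y\setminus D'$. Off $\Gamma$ we give $p_*E$ the metric obtained by summing $\tilde h$ over the sheets, and we still call it $\tilde h$.

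\emph{Step 2: blocks along the divisor.} For small $w\ne0$, the roots $b(w)$ of $f(\cdot,w)$ are separated by at least $3|w|^{k_0}$, for some $k_0$. Over $\{|z-b(w)|<|w|^{k_0}\}$, each local sheet of $Y$ has coordinates $(x,w)$ with $x^m=z-b(w)$. On this sheet the inclusion into $\CC^N$ has the form
\[
\iota(x,w)=\sum_{k\ge0}c_k(w)x^k,\qquad|c_k|\le C|w|^{-kk_0/m}.
\]
The $c_k$ are finitely valued and holomorphic in $w\neq0$, so they are Puiseux series. We have $c_0=O(|w|)$. Since $Y$ is smooth off $0$, we also have $c_1\ne0$, so $|c_1|$ is comparable to a power of $|w|$.

Fix a large integer $k_1$ divisible by all the indices $m$, and put
\[
\zeta:=\frac{z-b(w)}{w^{k_1}},\qquad\xi:=\frac{x}{w^{k_1/m}},\qquad\rho(w):=|c_1(w)|\,|w|^{k_1/m}.
\]
Thus $\xi^m=\zeta$. For $k_1$ large we have $\rho=o(|w|)$, and the terms of $\iota$ with $k\ge2$ are $o(\rho)$ when $\xi$ is bounded. Given $w_0$, write $\rho_0=\rho(w_0)$ and $u:=(w-w_0)/\rho_0$. On any fixed bidisc in $(\xi,u)$,
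\[
\rho_0^{-1}\bigl(\iota-\iota(0,w_0)\bigr)=c_0'(w_0)\,u+e(w_0)\,\xi+o(1)\qquad(w_0\to0),
\]
together with all derivatives. Here $c_0'$ is bounded and has $w$-component $1$, while $e$ is a unit vector with $w$-component $0$. So the bidiscs in $(\xi,u)$, which we call \emph{blocks}, are uniformly Euclidean at scale $\rho_0$. On them $d$ is comparable to $\rho_0|\xi|$.

Choose blocks, indexed by $\nu$, such that the discs $\{|u|<\frac14\}$ cover $D'\setminus\{0\}$ near $0$, and such that any fixed enlargements of the blocks have bounded overlap. Let $\chi_\nu$ be a partition of unity on $D'\setminus\{0\}$, supported in $\{|u|<\frac12\}$ and with uniform bounds in $u$. We regard $\chi_\nu$ as a function on the sheet that is independent of $\xi$. Let $\delta_\nu$ be the $L^2$ norm of $F_h$ on a sufficiently large fixed enlargement of the block. Then
\begin{equation}\label{eq:l2}
\sum_\nu\delta_\nu^2<\infty .
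\end{equation}

By Lemma~\ref{lem:hol}, the limit holonomy of $\tilde h$ is constant along each branch of $D'$, so only finitely many $\alpha$ occur. Near $0$, Proposition~\ref{prop:frame} therefore applies in every block, with $\delta=C\delta_\nu$ and uniform constants. Let $(s_a)$ be the resulting frame.

Near $\Gamma$, the bundle $p_*E$ is the orthogonal sum of the contributions of the local sheets. We treat each summand separately. It has the frame $m^{-1/2}\xi^ks_a$, $0\le k<m$, with weights $(\alpha_a+k)/m$. For the model metric these sections are orthogonal, as one sees by summing over the $m$-th roots of unity. We rename this frame $(s_a^\nu)$ and its weights $\alpha_a$. In the coordinates $(\zeta,u)$ it satisfies Proposition~\ref{prop:frame}(ii). By Corollary~\ref{cor:adapted}, the corresponding summand of $\V_t$ has the frame
\begin{equation}\label{eq:tframe}
\zeta^{\lceil t-\alpha_a\rceil}s_a^\nu .
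\end{equation}

\emph{Step 3: transition matrices.} Let $g$ be the transition matrix between the frames of two overlapping blocks, and write $\delta=\delta_\nu$. Let $g^0$ be the part of $g$ formed by the entries $g_{ab}$ with $\alpha_a=\alpha_b$. The multivalued holomorphic matrix $\hat g=(\zeta^{\alpha_a-\alpha_b}g_{ab})$ satisfies $\hat g^\dagger\hat g=I+O(\delta)$ in $C^1$ on $\{\frac1{10}\le|\zeta|\le1\}$. Applying $\dd$ gives $\dd\hat g=O(\delta)$, so $\hat g$ is locally within $O(\delta)$ of a constant unitary matrix. Going around the circle multiplies $\hat g_{ab}$ by $e^{2\pi\ii(\alpha_a-\alpha_b)}$. Hence $g-g^0=O(\delta)$, and $g^0$ is within $O(\delta)$ of a constant unitary matrix.

The transition matrix $g^t$ of the frames \eqref{eq:tframe} is holomorphic across $\zeta=0$. Its entries are those of $g$ multiplied by $1$ or $\zeta^{\pm1}$, and the entries of $g^0$ are unchanged. By the maximum principle and Cauchy's estimates, on $\{|\zeta|\le\frac12\}$ we have in $C^2$
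\begin{equation}\label{eq:gt}
g^t=g^0+O(\delta),\qquad(g^0)^\dagger g^0=I+O(\delta).
\end{equation}
The matrix $g^0$ does not depend on $t$, and $g^t-g^0$ has non-zero entries only where $\alpha_a\ne\alpha_b$.

\emph{Step 4: smooth metrics on $\V_t$.} Put
\[
\gamma_a(t):=\alpha_a+\lceil t-\alpha_a\rceil-t-\tfrac12,\qquad\text{so that}\qquad\int_0^1\gamma_a(t)\,dt=0 .
\]
Fix a smooth function $v$ of $|\zeta|$ that equals $\log|\zeta|^2$ for $|\zeta|\ge\frac14$. Let $K_t^\nu$ be the metric whose matrix in the frame \eqref{eq:tframe} is
\[
|f/\zeta|^{-2t-1}\diag\bigl(e^{\gamma_a(t)v}\bigr).
\]
The scalar factor has pluriharmonic logarithm, so it does not affect curvature. On $\{\frac14\le|\zeta|\le1\}$ the metric $K_t^\nu$ is flat and differs from $|f|^{-2t-1}\tilde h$ by a factor $I+O(\delta_\nu)$ in $C^2$. Let $\chi(|\zeta|)$ equal $0$ for $|\zeta|\le\frac13$ and $1$ for $|\zeta|\ge\frac12$. Define
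\[
h_t:=\chi\,|f|^{-2t-1}\tilde h+(1-\chi)\sum_\nu\chi_\nu K_t^\nu
\]
in the tubes $\{|\zeta|\le1\}$, and $h_t:=|f|^{-2t-1}\tilde h$ outside them. The tubes lie in $\{|z|\le C|w|\}$, so $h_t$ is a smooth metric on $\V_t$ on a punctured neighbourhood of $0$.

Outside the tubes, $\tr\Theta_{h_t}^2$ is the sum over the sheets of $\tr\Theta_{\tilde h}^2$, which is integrable. In a block, on $\{\frac14\le|\zeta|\le1\}$, the contribution of the sheet is $O(\delta_\nu^2)$ in the coordinates $(\zeta,u)$. By \eqref{eq:l2} this region also contributes an integrable form.

\emph{Step 5: cancellation.} Consider $\{|\zeta|\le\frac13\}$ in block $\nu$, and discard the scalar factor. By \eqref{eq:gt}, the matrix of $h_t$ in the frame \eqref{eq:tframe} is $\diag(e^{\gamma_av})(I+\epsilon^t)$, with $\epsilon^t=O(\delta_\nu)$ in $C^2$. The entries of $g^t-g^0$ enter the diagonal of $\epsilon^t$ only quadratically. Thus
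\[
\epsilon^t_{aa}=\epsilon_a+O(\delta_\nu^2),\qquad\epsilon_a:=\sum_{\nu'}\chi_{\nu'}\bigl(((g^0_{\nu'\nu})^\dagger g^0_{\nu'\nu})_{aa}-1\bigr),
\]
where $g_{\nu'\nu}$ expresses the frame of block $\nu$ in that of block $\nu'$. The function $\epsilon_a$ is independent of $t$.

The curvature of the diagonal metric is $\diag(\gamma_a)\,\db\dd v$. The first-order change in its $a$-th diagonal entry is $\db\dd\epsilon^t_{aa}$. Since $v$ depends on $\zeta$ alone, $(\dd\db v)^2=0$. Therefore
\begin{equation}\label{eq:linear}
\tr\Theta_{h_t}^2=2\sum_a\gamma_a(t)\,\ddb v\wedge\ddb\epsilon_a+O(\delta_\nu^2).
\end{equation}

Choose $0=t_0<\dots<t_l=1$ containing all the weights on all the branches. Let $\tau_j$ and $\mu_j$ be the midpoint and the length of $(t_{j-1},t_j]$. On this interval $\V_t$ is constant and every $\gamma_a$ is affine. Hence $\sum_j\mu_j\gamma_a(\tau_j)=0$. By \eqref{eq:linear} and \eqref{eq:l2}, the form $\sum_j\mu_j\tr\Theta_{h_{\tau_j}}^2$ is integrable. Proposition~\ref{prop:criterion} shows that every $\V_{\tau_j}$ extends. Each $\V_t$ is one of these sheaves multiplied by a power of $f$, so the proof is complete.
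\end{proof}

\section{From finite energy to parabolic sheaves in higher dimensions}\label{sec:higher}

We now prove Theorem~\ref{thm:local}. Slicing by surfaces follows \cite{BS}, and the use of (F4) follows \cite{UY}.

Fix $t$ and a point of $\X$. Choose a finite map $p$ from a neighbourhood of this point onto a neighbourhood of $0\in\CC^n$. Let $\Gamma$ be a hypersurface containing $p(D\cup\Sing\X)$. Off $\Gamma$ the sheaf $V:=p_*E$ is reflexive. It is locally free outside $A':=p(A)\setminus\Gamma$, which is analytic of codimension at least three in the complement of $\Gamma$. It suffices to prove that $p_*\E_t$ is coherent.

\emph{Step 1: slices.} Almost every line through $0$ meets $\Gamma$ discretely and misses $A'$. Take such a line as the $z$-axis. After rescaling, there is a polydisc $W\subset\CC^{n-1}$ such that $\{\frac12\le|z|\le1\}\times\overline W$ misses $\Gamma\cup A'$. Let $C_w$ be the inverse image of the disc over $w$. For almost every $w$, Lemma~\ref{lem:disc} shows that the sections of order at least $t$ on $C_w$ form a vector bundle. Let $V_w$ be its direct image on the disc.

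Let $\ell\subset W$ be a line in a coordinate direction, and let $Y_\ell$ be the inverse image of $\{|z|<1\}\times\ell$. By Sard's theorem and the coarea formula, almost every $Y_\ell$ misses $A$ and satisfies the hypotheses of Theorem~\ref{thm:surface}. The direct image of the resulting sheaf on $Y_\ell$ is reflexive on a smooth surface, hence is a vector bundle. By Corollary~\ref{cor:adapted}, it restricts to $V_w$ for almost every $w\in\ell$.

\emph{Step 2: a meromorphic frame.} Trivialize $V$ on $\{\frac12<|z|<1\}\times W$. Each invertible holomorphic matrix $g(z)$ on the annulus defines a gluing with the trivial bundle near $z=\infty$, and hence bundles $\overline V_w$ on $\PP^1$. For each $w$, the set of $g$ that make $\overline V_w$ trivial is open and non-empty. A countable dense set of gluings therefore contains one for which the set $G:=\{w:\overline V_w\text{ is trivial}\}$ has positive measure. We fix this gluing. By Step 1 and semicontinuity, $G$ meets almost every coordinate line in a set that is null or of full measure. So $G$ has full measure.

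For $w\in G$, let $s(\cdot,w)$ be the frame of $\overline V_w$ equal to $I$ at infinity. Both $G$ and $s$ are measurable. Indeed, by Montel's theorem, the pairs consisting of $w$ and a section satisfying the growth bound with a given constant form a relatively closed set. Also, $w\in G$ exactly when evaluation at infinity is bijective on $H^0(\overline V_w)$.

By Step 1 and the coherence of direct images, $s$ is meromorphic over almost every coordinate line $\ell$. It is also holomorphic in $z$. By (F4), $s$ agrees almost everywhere with a meromorphic frame of $V$ on $(\PP^1\times W)\setminus(\Gamma\cup A')$.

The polar divisors of $s$ and $s^*$ miss almost every vertical line. They are therefore unions of vertical lines, and are determined by their traces on $\{z=\infty\}$. So there is a function $q\in\OO(W)$, $q\not\equiv0$, such that $qs$ and $qs^*$ are holomorphic. They extend across $A'$ by reflexivity. By Lemma~\ref{lem:slice} and the remark following it:
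\begin{itemize}[leftmargin=2em]
\item the members of $qs$ are sections of $p_*\E_t$;
\item the pairing of any local section of $p_*\E_t$ with $qs^*$ extends holomorphically across $\Gamma$.
\end{itemize}
In particular, $s$ is a basis of $p_*\E_t$ wherever $q\ne0$.

\emph{Step 3: coherence.} Carry out Steps 1 and 2 for $n$ linearly independent choices of the $z$-axis. This gives frames $s^{(k)}$ and functions $q_k$. No hypersurface is invariant in $n$ independent directions, so $\Sigma:=\{q_1=\dots=q_n=0\}$ has codimension at least two.

Pairing with all the $q_ks^{(k)*}$ embeds $p_*\E_t$ in a free sheaf. Let $\mathcal F$ be the coherent subsheaf generated by the images of the $q_ks^{(k)}$. Then $p_*\E_t=\mathcal F$ off $\Sigma$. Sections of $\E_t$ extend across analytic sets of codimension two, because $E$ is reflexive and the growth condition is imposed only almost everywhere on $D$. Hence $p_*\E_t=\mathcal F^{**}$, and $\E_t$ is coherent and reflexive.

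The family $(\E_t)$ is decreasing and left-continuous, and $\E_{t+1}=\E_t(-D)$. So it is a parabolic sheaf.

By Step 2, for almost every $w$ and all rational $t$, the restriction of $\E_t$ to $C_w$ is the sheaf of sections of order at least $t$ on $C_w$. An adapted frame $(e_a)$ of $\E_*$ therefore restricts to an adapted frame on $C_w$. By Lemma~\ref{lem:disc}(i), $h$ is equivalent to $K_\alpha$ on $C_w$ in this frame. Thus $e_a$ and $e_a^*$ have orders at least $\alpha_a$ and $-\alpha_a$. Lemma~\ref{lem:slice} now gives the same equivalence on almost every disc of any divisor chart. This proves Theorem~\ref{thm:local}. \qed

\section{From stable parabolic sheaves to Hermitian--Einstein metrics}\label{sec:existence}

From now on $\X$ is compact and $\omega$ is Gauduchon. In this section $\E_*$ is a parabolic sheaf, $\lambda:=\lambda(\E_*)$, and $X^\circ\subset X$ is the set where $\E_0$ is locally free.

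\subsection{Model metrics}

By Hironaka's theorems there is a finite composition of blow-ups $\pi:\widetilde X\to\X$, which is an isomorphism over $X^\circ$ and over the generic points of $D$, such that:
\begin{itemize}[leftmargin=2em]
\item $\widetilde X$ and the strict transform $\widetilde D$ are smooth;
\item $\widetilde E:=\pi^*\E_0/\text{torsion}$ is locally free;
\item the parabolic flags extend to flags of subbundles of $\widetilde E|_{\widetilde D}$.
\end{itemize}
For the last property, resolve the meromorphic section of the flag bundle by blowing up smooth centres in $\widetilde D$. The exceptional locus is the support of an effective divisor $G$ with $-G$ relatively ample. We identify $X^\circ$ with $\widetilde X\setminus(\widetilde D\cup G)$ and write $\omega$ for $\pi^*\omega$.

Let $s_G$ and $s_D$ be the canonical sections of $G$ and $\widetilde D$. For suitable metrics they have norm at most $1$, and with $\psi:=\log\|s_G\|^2$ the form $\tilde\omega:=C_0\omega+\ddb\psi$ extends to a Hermitian metric on $\widetilde X$. Since $\omega$ degenerates at every point of $G$,
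\begin{equation}\label{eq:barrier}
\Delta\psi\to+\infty\quad\text{at }G .
\end{equation}

Fix $\beta>0$ smaller than the distance to $\ZZ$ of every non-zero difference of two weights on a component of $D$. For small $c>0$ put
\[
\Psi:=\psi+c\|s_D\|^{2\beta}-c\le0,\qquad\Omega:=C_0\omega+\ddb\Psi .
\]
Near $\widetilde D=\{z=0\}$, the form $\Omega$ is equivalent to $\tilde\omega+|z|^{2\beta-2}\ii\,dz\wedge d\bar z$.

Cover $\widetilde X$ by finitely many charts with adapted frames, and glue the metrics $K_\alpha$ by a partition of unity. Call the result $h_0$. Choose rational weights $\alpha^j\to\alpha$ in $[0,1)$ with the same ordering and the same coincidences, and define $h_j$ from them in the same way.

In the multivalued frame $(z^{-\alpha_a}e_a)$, the matrix of $h_0$ is $\sum\chi_\nu\hat g_\nu^\dagger\hat g_\nu$. Each entry of $\hat g_\nu$ is $z^\gamma$ times a holomorphic function, with $\gamma=0$ or $\gamma\ge\beta$. The same holds for $h_j$ when $j$ is large. The curvature involves only first derivatives of the $\hat g_\nu$, so
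\begin{equation}\label{eq:model}
|\Theta_{h_0}|_\Omega\le C,\qquad|\Theta_{h_j}|_\Omega\le C,
\end{equation}
uniformly in $j$. We put $\Phi:=\Lambda\Theta_{h_0}-\lambda$.

\begin{lemma}\label{lem:degree}
Let $\mathcal S$ be a saturated coherent subsheaf of $\E_0|_{X^\circ}$ whose $h_0$-orthogonal projection $\Pi$ satisfies $\db\Pi\in L^2$. Then $\mathcal S$ extends to a saturated subsheaf of $\E_0$, and
\[
\int_{X^\circ}\bigl(\tr(\Pi\Lambda\Theta_{h_0})-|\db\Pi|^2\bigr)\omega^n=2\pi n\pardeg\mathcal S_* .
\]
In particular, $\int\tr\Phi\,\omega^n=0$.
\end{lemma}

\begin{proof}
Work first in a divisor chart at a generic point. By the Gauss--Codazzi formula, the line bundle $\det\mathcal S$ has integrable curvature on almost every punctured disc. It then has a holomorphic generator $v$ for which $\log|v|$ is the sum of a multiple of $\log|z|$ and the potential of a finite measure. The circle means of $\log^+|v|$ are $O(\log(1/|z|))$, so the Pl\"ucker coordinates of $v$ are meromorphic at $z=0$. By (F4), the ratios of the Pl\"ucker coordinates of $\mathcal S$ extend meromorphically across the generic points of $D$. They extend across the remaining set of codimension two by Levi's theorem. Hence $\mathcal S$ extends.

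Let $\widetilde{\mathcal S}\subset\widetilde E$ be the corresponding saturated subsheaf. Give $L:=\det\widetilde{\mathcal S}$ a smooth metric, and let $v$ be the natural map from $L$ to the exterior power of $\widetilde E$. Let $w_i$ be the sum of the weights of $\mathcal S_*$ along $D_i$, and put
\[
\phi:=\log|v|_{h_0}^2-\sum_iw_i\log\|s_{\widetilde D_i}\|^2 .
\]
On a Zariski open set, the induced curvature of $\det\mathcal S$ is $\Theta_L+\sum w_i\Theta_{\OO(\widetilde D_i)}-\ddb\phi$.

By \eqref{eq:model} we have $\ddb\phi\ge-C\Omega$ on that set. Also $\phi$ is bounded near the generic point of every divisor of $\widetilde X$. So $\phi+C\|s_D\|^{2\beta}$ is quasi-plurisubharmonic on $\widetilde X$, and its complex Hessian puts no mass on proper analytic subsets. The same is true of $\|s_D\|^{2\beta}$. The Gauduchon condition then gives $\int\ddb\phi\wedge\omega^{n-1}=0$ over the open set. The formula now follows from Gauss--Codazzi.
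\end{proof}

\subsection{The perturbed equation}

\begin{proposition}\label{prop:pert}
For each $\tau\in(0,1]$, equation \eqref{eq:pert} with $h=h_0$ has a solution $H_\tau=h_0e^\sigma$ on $X^\circ$ with $\sigma\in L^1$. With $C$ independent of $\tau$, it satisfies
\begin{enumerate}
\item $|\sigma|\le C(1+\|\sigma\|_{L^1})-C\Psi$;
\item $\int(\Lambda P+\tr(\sigma\Phi))\,\omega^n\le0$ and $\int\tr\sigma\,\omega^n=0$;
\item $\int|\Theta_{H_\tau}|^2\omega^n\le C\int(1+|\sigma|^2)\,\Omega\wedge\omega^{n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: orbifold approximation.} Let $N_j$ be a common denominator of the weights $\alpha^j$. Let $X_j$ be the orbifold obtained from $\widetilde X$ by giving $\widetilde D$ the order $N_j$. The description of $h_j$ above shows that it is a smooth metric on an orbifold bundle over $X_j$. For small $c_j,\varepsilon_j>0$ the form
\[
\omega_j:=\omega+\varepsilon_j\bigl(\tilde\omega+c_j\ddb\|s_D\|^{2/N_j}\bigr)\ge\omega
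\]
is a Hermitian metric on $X_j$. We have $d\omega_j=(1+C_0\varepsilon_j)d\omega$. So $d\omega_j$ and $\dd\db\omega_j$ are bounded with respect to $\omega_j$, uniformly in $j$.

Any product of $n$ of the forms $\omega$, $\Omega$, $\omega_j$ has a density on $\widetilde X$ that lies in $L^q$ for some $q>1$. We can therefore choose $\varepsilon_j$ so small that $\omega_j\to\omega$ smoothly on compact subsets of $X^\circ$ and
\begin{equation}\label{eq:tv}
\int(1+\Psi^2)\,\Omega^k\wedge(\omega_j^{n-k}-\omega^{n-k})\to0\qquad(k=0,1,2).
\end{equation}
By (F3), there is a solution $H_j=h_je^{\sigma_j}$ of \eqref{eq:pert} on $(X_j,\omega_j)$. Below, a subscript $j$ on $\Lambda$, $\Delta$ or $P$ refers to these data.

\emph{Step 2: a pointwise bound.} By \eqref{eq:model}, we have $|\Lambda_j\Theta_{h_j}|\le C\Lambda_j\Omega\le C\Delta_j\Psi+C$. With \eqref{eq:dist} this gives
\begin{equation}\label{eq:sub}
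\Delta_j(|\sigma_j|+C\Psi)\ge\tau|\sigma_j|-C\quad\text{on }X^\circ .
\end{equation}
For $\epsilon>0$, the function $|\sigma_j|+C\Psi+\epsilon\log\|s_D\|$ attains its maximum in $X^\circ$. Applying \eqref{eq:sub} there and letting $\epsilon\to0$, we find
\begin{equation}\label{eq:C0}
|\sigma_j|\le C/\tau-C\Psi .
\end{equation}
By (F2), a subsequence of $\sigma_j$ converges smoothly on compact subsets of $X^\circ$ to a solution $\sigma$.

The function $u:=|\sigma|+C\Psi+\psi$ is bounded above and tends to $-\infty$ at $G$. It satisfies $\Delta u\ge\Delta\psi-C$, and this inequality extends across $\widetilde D\setminus G$. By \eqref{eq:barrier}, $u$ is a strict subsolution in a neighbourhood of $G$ that does not depend on $\tau$. So its supremum is attained outside that neighbourhood, where $\omega$ is a smooth metric. The local mean value inequality gives $\sup u\le C(1+\|\sigma\|_{L^1})$, which proves (i).

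\emph{Step 3: integral identities.} Integrating \eqref{eq:BC1} on $X_j$ gives
\begin{equation}\label{eq:int}
\int\Bigl(\Lambda_jP_j+\tau|\sigma_j|^2+\tr\bigl(\sigma_j(\Lambda_j\Theta_{h_j}-\lambda)\bigr)\Bigr)\omega_j^n=\frac n2\int|\sigma_j|^2\,\ddb\omega_j^{n-1}.
\end{equation}
By \eqref{eq:model}, \eqref{eq:tv} and \eqref{eq:C0}, dominated convergence applies to every term except the first. The right side tends to $0$, because $\omega$ is Gauduchon. Fatou's lemma then gives the inequality in (ii).

In the same way we may integrate the identity $\Delta_j\tr\sigma_j=\tr(\Lambda_j\Theta_{h_j}-\lambda)+\tau\tr\sigma_j$ and pass to the limit. With Lemma~\ref{lem:degree} this gives $\int\tr\sigma\,\omega^n=0$.

\emph{Step 4: the energy.} Pointwise we have
\[
|\Theta_{H_j}|^2\omega_j^n=|\lambda-\tau\sigma_j|^2\omega_j^n-n(n-1)\tr\Theta_{H_j}^2\wedge\omega_j^{n-2}.
\]
By \eqref{eq:BC2} on the compact orbifold $X_j$,
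\[
\int\tr\Theta_{H_j}^2\wedge\omega_j^{n-2}=\int\tr\Theta_{h_j}^2\wedge\omega_j^{n-2}-2\int\bigl(\tr(\sigma_j\Theta_{h_j})+Q_j\bigr)\wedge\ddb\omega_j^{n-2}.
\]
The first term on the right is bounded by $C\int\Omega^2\wedge\omega_j^{n-2}\le C$. The form $\dd\db\omega_j^{n-2}$ is bounded with respect to $\omega_j$, and $0\le Q_j\le P_j$. So the second term is bounded by
\[
C\int|\sigma_j|\,\Omega\wedge\omega_j^{n-1}+C\int\Lambda_jP_j\,\omega_j^n .
\]
The last integral is estimated by \eqref{eq:int}. Letting $j\to\infty$ and using $\omega\le C\Omega$, we obtain (iii).
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:existence}
If $\E_*$ is stable, then $\E_0|_{X^\circ}$ has a finite-energy Hermitian--Einstein metric $H$ with constant $\lambda(\E_*)$, and $|\log(h_0^{-1}H)|\le C(1-\Psi)$. In particular, $H$ is uniformly equivalent to $K_\alpha$ near generic points of $D$, and its parabolic sheaf is $\E_*$.
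\end{theorem}

\begin{proof}
Write $\sigma_\tau$ for the solution in Proposition~\ref{prop:pert}. Suppose $\|\sigma_\tau\|_{L^1}$ stays bounded along some sequence $\tau\to0$. Then (i), (iii) and (F2) give the required metric in the limit.

Otherwise, put $u_\tau:=\sigma_\tau/\|\sigma_\tau\|_{L^1}$. By (i), we have $|u_\tau|\le C-C\Psi/\|\sigma_\tau\|_{L^1}$. We apply Simpson's argument \cite[Lemmas 5.4--5.7]{Sim}. In an eigenbasis of $\sigma$ with eigenvalues $x_a$,
\[
\Lambda P=\sum_{a,b}\frac{e^{x_a-x_b}-1}{x_a-x_b}\,|(\db\sigma)^a_b|^2 .
\]
By (ii), $u_\tau$ is therefore bounded in $W^{1,2}$ on compact subsets of $X^\circ$. A subsequence converges weakly there, and almost everywhere, to a bounded endomorphism $u$. Since $(1-\Psi)\,\Omega\wedge\omega^{n-1}$ is integrable, dominated convergence gives
\[
\|u\|_{L^1}=1,\qquad\int\tr u\,\omega^n=0,\qquad\int\tr(u_\tau\Phi)\,\omega^n\to\int\tr(u\Phi)\,\omega^n .
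\]

Let $y_a$ be the eigenvalues of $u$. Lower semicontinuity in (ii) shows that $(\db u)^a_b=0$ whenever $y_a\ge y_b$, and that
\[
\int\Bigl(\tr(u\Phi)+\sum_{y_a<y_b}\frac{|(\db u)^a_b|^2}{y_b-y_a}\Bigr)\omega^n\le0 .
\]
Hence the eigenvalues are constant, and they are not all equal. Let $y^{(1)}<\dots<y^{(l)}$ be their distinct values, and let $\Pi_k$ be the projection onto the first $k$ eigenspaces. Then $\db\Pi_k\in L^2$ and $(1-\Pi_k)\db\Pi_k=0$. Since $\int\tr\Phi\,\omega^n=0$, the last inequality reads
\[
\sum_{k<l}(y^{(k+1)}-y^{(k)})\int\bigl(\tr(\Pi_k\Phi)-|\db\Pi_k|^2\bigr)\omega^n\ge0 .
\]
By the regularity theorem of Uhlenbeck--Yau \cite{UY}, each $\Pi_k$ defines a saturated subsheaf on $X^\circ$. By Lemma~\ref{lem:degree}, one of these extends to a proper subsheaf whose parabolic slope is at least that of $\E_*$. This contradicts stability.
\end{proof}

\section{Polystability, uniqueness and compactness}\label{sec:poly}

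\subsection{A vanishing lemma}

\begin{lemma}\label{lem:bochner}
Let $\Sigma\subset\X$ be analytic of codimension at least two. Let $(V,H)$ be a Hermitian--Einstein bundle on $X\setminus\Sigma$ with $F_H\in L^2$ and constant $\lambda\le0$. If $\phi$ is a holomorphic section of order at least $0$, then $\phi$ is parallel and $\lambda\phi=0$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ contains $\Sing\X$ and $\Sing D$. The function $u:=\log^+|\phi|$ satisfies $\Delta u\ge0$ on $X\setminus\Sigma$. By \eqref{eq:supz}, $\sup_zu$ is locally square-integrable in $w$ in a divisor chart. Logarithmic cutoff functions $\chi_\varepsilon(|z|)$ satisfy $\int(|d\chi_\varepsilon|+|\dd\db\chi_\varepsilon|)\to0$ on each disc. So $\Delta u\ge0$ holds weakly on $\X\setminus\Sigma$.

We next show that $u\in L^2(\X)$. Locally $\omega^n\le C\sum p^*dV$, where the sum is over finitely many finite linear projections $p$ to $\CC^n$. Fix one of them. Choose coordinates as in Section~\ref{sec:higher}, with $\Gamma\supset p(D\cup\Sigma)$. On almost every curve $C_w$, the function $u$ is bounded and $\ddb u\ge-C|F_H|\omega$. These curves have uniformly bounded area.

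Let $p_*u$ be the sum of $u$ over the fibres of $p$. On the disc over $w$, its Laplacian is bounded below by minus a measure of mass at most $C\|F_H\|_{L^2(C_w)}$. Its boundary values are uniformly bounded. Hence its $L^2$ norm on the disc is at most $C(1+\|F_H\|_{L^2(C_w)})$. This bound is square-integrable in $w$, so $u\in L^2$.

The set $\Sigma$ is covered by $O(\rho^{4-2n})$ ambient balls of radius $\rho$, and each of them meets $\X$ in volume $O(\rho^{2n})$. So there are cutoff functions $\chi_\rho$ that vanish near $\Sigma$, equal $1$ outside a set $T_\rho$ of volume $O(\rho^4)$, and satisfy $|d\chi_\rho|+|\dd\db\chi_\rho|\le C\rho^{-2}$. By the Gauduchon condition,
\[
\int\chi_\rho\,\Delta u\,\omega^n=n\int u\,\ddb(\chi_\rho\omega^{n-1})\le C\|u\|_{L^2(T_\rho)}\to0 .
\]
Thus $\Delta u=0$ on the connected manifold $\X\setminus\Sigma$. Since $u\ge0$, it is either identically zero or everywhere positive. Applying this to all constant multiples of $\phi$ shows that $|\phi|$ is constant. The identity $\Delta|\phi|^2=|\nabla\phi|^2-\lambda|\phi|^2$ finishes the proof.
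\end{proof}

\subsection{The correspondence}

\begin{proposition}\label{prop:polystable}
Let $(E,H)$ be a finite-energy Hermitian--Einstein pair with constant $\lambda$, and let $\E_*$ be its parabolic sheaf. Then $\lambda=\lambda(\E_*)$ and $\E_*$ is polystable. Two such pairs with isomorphic parabolic sheaves are isometric.
\end{proposition}

\begin{proof}
Let $\mathcal S\subset\E_0$ be saturated of rank $k$. Its determinant is a parabolic sheaf $L_*$ of rank one and of the same parabolic degree. By Theorem~\ref{thm:existence}, it has a finite-energy Hermitian--Einstein metric with constant $k\lambda(\mathcal S_*)$. Off an analytic set of codimension two, the natural map $\phi:L\to\Lambda^kE$ is a non-zero section of a Hermitian--Einstein bundle with constant $k\lambda-k\lambda(\mathcal S_*)$. It has order at least $0$ by Theorem~\ref{thm:local}. Lemma~\ref{lem:bochner} gives $\lambda(\mathcal S_*)\le\lambda$, and shows that $\phi$ is parallel in the case of equality.

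For $\mathcal S=\E_0$ the inverse of $\phi$ also has order at least $0$, so $\lambda=\lambda(\E_*)$. Hence $\E_*$ is semistable. If a proper $\mathcal S$ has the same slope, it is parallel. Its orthogonal projection is then holomorphic and extends over $X$ by reflexivity. So $(E,H)$ splits as an orthogonal sum of two finite-energy pairs with the same constant, and $\E_*$ splits accordingly. Induction on the rank proves polystability.

Finally, let $\phi$ be an isomorphism between the parabolic sheaves of two pairs. Their Einstein constants agree, and $\phi$ has order at least $0$ by Theorem~\ref{thm:local}. So $\phi$ is parallel by Lemma~\ref{lem:bochner}. Then $\phi(\phi^\dagger\phi)^{-1/2}$ is a holomorphic isometry, which extends over $X$ by reflexivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map is well defined and injective by Theorem~\ref{thm:local} and Proposition~\ref{prop:polystable}. Applying Theorem~\ref{thm:existence} to the stable summands of a polystable sheaf shows that it is surjective. By injectivity, every finite-energy Hermitian--Einstein pair is isometric to a direct sum of pairs constructed in Theorem~\ref{thm:existence}. This gives the assertion about generic points of $D$.
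\end{proof}

\subsection{Compactness}\label{sec:compact}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
The energy bound also bounds the Einstein constants. We apply interior Uhlenbeck compactness on the manifold $X$; see \cite{Tian}, and \cite{CW} for Hermitian metrics. A subsequence converges smoothly modulo gauge outside a closed set $S\subset X$ of locally finite $(2n-4)$-dimensional measure. By \cite{BS,CW}, the limit defines a reflexive sheaf on $X$ with a Hermitian--Einstein metric that is smooth on its locally free locus. Its energy is at most $c$ by Fatou's lemma. Theorem~\ref{thm:main} identifies it with a polystable parabolic sheaf.

Pass to a further subsequence along which the weights converge in $\RR/\ZZ$, and fix a divisor chart at a generic point of $D_i$. Almost every disc in this chart has three properties. It misses $S$. On it, each $H_j$ and the limit metric are equivalent to their models. Finally, by Fatou's lemma, the norms $\kappa_j$ of $F_{H_j}$ on the disc are bounded along some subsequence.

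By Lemma~\ref{lem:disc}(iii), the holonomy of $H_j$ around $\{|z|=\rho\}$ lies within $C\kappa_j\rho$ of the class determined by its weights. Let $j\to\infty$ along that subsequence, and then let $\rho\to0$. This identifies the weights of the limit with the limit of the weights.

For $n=2$, every reflexive sheaf on $X$ is locally free, which gives the last assertion.
\end{proof}

\end{document}
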